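# Microstates free entropy dimension of finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mineyev and Shlyakhtenko proved that the non-microstates free entropy dimension of a finitely generated group is $\beta_1-\beta_0+1$. We prove the same formula for the microstates free entropy dimension of every finitely presented hyperlinear group. Consequently, among finitely presented sofic groups, the tracial group von Neumann algebra determines whether $\beta_1$ vanishes. The proof also shows that every finitely presented group with $\beta_1>0$ is Cartan-rigid.

## 1. Introduction

Let $G$ be a nontrivial finitely generated group with $\ell^2$-Betti numbers $\beta_i(G)$, and put
$$\delta^{(2)}(G)=\beta_1(G)-\beta_0(G)+1.$$
Let $X$ be a finite tuple of self-adjoint elements generating $\mathbb CG$. The main theorem of Mineyev and Shlyakhtenko [MS], whose upper bound comes from [CS], is $\delta^*(X)=\delta^\star(X)=\delta^{(2)}(G)$. By [BCG], Voiculescu's microstates dimensions $\delta_0$ and $\delta$ therefore satisfy
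$$\delta_0(X)\le\delta(X)\le\delta^*(X)=\delta^\star(X)=\delta^{(2)}(G).\tag{1.1}$$

Equality throughout is a stronger statement, since lower bounds on $\delta_0$ have structural consequences for $L(G)$ [V2]. It requires that $G$ be *hyperlinear*, that is, that $L(G)$ embed in an ultrapower of the hyperfinite II$_1$ factor. Otherwise $\delta_0=-\infty$. Shlyakhtenko [S1] asked when equality holds, and suggested that it should hold for residually finite groups. One cannot appeal to a general identity between the two free entropies, since they can differ [O2].

### Previous results

For hyperlinear groups, the best results I know of are the following.

- Equality holds when $\beta_1(G)=0$, by Jung's hyperfinite monotonicity [J2].
- Brown, Dykema and Jung [BDJ] proved equality for a class of groups built by amalgamation over amenable subgroups, including surface groups.
- Shlyakhtenko [S1] bounded $\delta_0$ below using derivations with polynomial or analytic coefficients, in particular cocycles $G\to\mathbb CG$. For one-ended groups such cocycles give only $\delta_0\ge1$.
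- Dabrowski [Da] treated derivations under Lipschitz-type hypotheses. For $\ell^2$-cocycles he reduced the construction of the required deformation to the non-explosion of a Markov chain.

### New results

Fix generators $g_1,\dots,g_n\neq1$. The Cayley graph has edge set $E=G\times\{1,\dots,n\}$, where $e=(h,j)$ runs from $e^-=h$ to $e^+=hg_j$. Put $df(e)=f(e^+)-f(e^-)$. We say that $G$ satisfies **(F)** if the following holds for some such generating set.

> **(F)** There is $L$ such that every $\omega\in\ell^2(E)$ whose signed sum around each closed path of length at most $L$ is zero has the form $df$, for some function $f$ on $G$.

Every finitely presented group satisfies (F), as does every group of type $FP_2(\mathbb Q)$.

Condition (F) also holds if the von Neumann dimensions of kernels of matrices over $\mathbb ZG$ have a common denominator. Indeed, the forms that sum to zero around closed paths of length at most $L$ constitute such a kernel, and these kernels decrease with $L$, so they stabilize. This covers all finitely generated linear groups in characteristic zero, which virtually satisfy the Atiyah conjecture by [FL].

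**Theorem A.** *Let $G$ be hyperlinear and satisfy (F). For instance, $G$ may be any finitely presented sofic group. Then every finite self-adjoint generating tuple $X$ of $\mathbb CG$ satisfies*
$$\delta_0(X)=\delta(X)=\delta^*(X)=\delta^\star(X)=\beta_1(G)-\beta_0(G)+1.$$

The value of $\beta_1(G)$ is not determined by $L(G)$, because the free group factors are isomorphic [O1]. Whether its vanishing is determined is recorded as open in [S3].

**Corollary B.** *Let $G$ be an infinite finitely presented sofic group. Then $L(G)$ is strongly 1-bounded if and only if $\beta_1(G)=0$. If $H$ is another such group and $(L(G),\tau)\cong(L(H),\tau)$, then $\beta_1(G)=0$ if and only if $\beta_1(H)=0$.*

The implication from $\beta_1=0$ to strong 1-boundedness is due to Shlyakhtenko [S2]. The converse is new. The next result does not assume hyperlinearity.

**Theorem C.** *Let $G$ satisfy (F) and $\beta_1(G)>0$. Then $L(G)$ has no Cartan subalgebra. For every free ergodic probability measure preserving action $G\curvearrowright Y$, the algebra $L^\infty(Y)$ is the unique Cartan subalgebra of $L^\infty(Y)\rtimes G$ up to unitary conjugacy.*

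This uniqueness was known for weakly amenable groups with $\beta_1>0$ [PV], and for free products and various amalgams and HNN extensions [Io, DI, Va].

I do not know whether (F) can be removed from these theorems. It is used only in Proposition 3.2.

### Method

We follow the strategy of [S1], where the use of free stochastic equations is credited to Guionnet. We integrate a cocycle to embeddings $L(G)\to L(G)*L(\mathbb F_\infty)$ and then count microstates.

The new ingredient is Proposition 3.2. It produces cocycles of almost full dimension that satisfy a Lyapunov inequality for the effective resistance, and this inequality rules out explosion. The cocycles are obtained by cutting the Cayley graph along level sets of the Gaussian free field and averaging.

Three further ideas are borrowed. Truncation of functions is used as in [MS]. The conditional estimate in Lemma 3.1 adapts an argument of Schramm and Sheffield [SS]. Restricting cocycles to the pieces of a sparsely cut complex was suggested by Lackenby's work [La].

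## 2. Functions of finite energy

In Sections 2 and 3, Hilbert spaces are real. We identify a path with its signed edge vector in $\ell^2(E)$. Let
$$Z=\{df: f:G\to\mathbb R\}\cap\ell^2(E).$$
This is the orthogonal complement of the closed paths. Let $P$ be the projection onto $Z$. For an operator $T$ on $\ell^2(E)$, put $\operatorname{Tr}T=\sum_j\langle T1_{(1,j)},1_{(1,j)}\rangle$. This is a trace on the $G$-equivariant operators, and [MS, Lemma 3.2] gives
$$\operatorname{Tr}P=\delta^{(2)}(G).\tag{2.1}$$

For a path $\gamma$ from $x$ to $y$, put $b_{xy}=P\gamma$. This does not depend on $\gamma$, and
$$\langle df,b_{xy}\rangle=f(y)-f(x)\quad(df\in Z),\qquad b_{xy}+b_{yz}=b_{xz}.$$
The free effective resistance is $R(x,y)=\|b_{xy}\|^2$. It is at most $1$ for adjacent vertices, and
$$R(x,h)+R(h,y)-R(x,y)=2\langle b_{hx},b_{hy}\rangle.\tag{2.2}$$

For $h\in K\subset G$, let $Q_K$ be the projection onto the closed span of $\{b_{hz}:z\in K\}$. For $df\in Z$, we have $Q_Kdf=0$ exactly when $f$ is constant on $K$. We say that $K$ *separates* $x$ and $y$ if every path from $x$ to $y$ has a vertex in $K$, endpoints included.

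**Lemma 2.1.** *Let $h\in K\subset G$ and $x,y\in G$.*

*(a) $\langle b_{hx},b_{hy}\rangle\ge0$.*

*(b) If $K$ is finite, there is a probability vector $p_K(x,\cdot)$ on $K$ such that*
$$Q_Kb_{hx}=\sum_{z\in K}p_K(x,z)b_{hz}.$$
*If $x\notin K$ is adjacent to $z\in K$, then $p_K(x,z)\ge\frac1{2n}$ and $0<\|(1-Q_K)b_{hx}\|\le1$.*

*(c) If $K$ separates $x$ and $y$, then $\langle b_{hx},b_{hy}\rangle=\langle Q_Kb_{hx},Q_Kb_{hy}\rangle$.*

*Proof.* (a) Write $b_{hx}=df$ with $f(h)=0$, so that $f(x)=\|df\|^2$. The truncation $f_+=\max(f,0)$ satisfies $\|df_+\|\le\|df\|$ and $\langle df_+,df\rangle=f_+(x)=\|df\|^2$. Hence $f_+=f$, and $\langle b_{hx},b_{hy}\rangle=f(y)\ge0$.

(b) For $z\in K$, let $f_z$ be the function that agrees with $1_z$ on $K$ and has $df_z=Q_Kd1_z$. It is the unique minimizer of $\|df\|$ among functions with these values on $K$. By truncation, $f_z\ge0$. Since $Q_Kd1_K=0$, we have $\sum_zf_z=1$.

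For every $df\in Z$ we have $Q_Kdf=\sum_zf(z)df_z$, and so
$$\langle df,Q_Kb_{hx}\rangle=\sum_zf_z(x)\big(f(z)-f(h)\big).$$
Thus we may take $p_K(x,z)=f_z(x)$.

If $x\notin K$, then $df_z\perp d1_x$, so $f_z(x)$ is the average of $f_z$ over the $2n$ neighbours of $x$, counted with multiplicity. When $z$ is a neighbour, this gives $f_z(x)\ge\frac1{2n}$. In that case also $\|(1-Q_K)b_{hx}\|\le\|b_{hx}-b_{hz}\|\le1$. The vector $(1-Q_K)b_{hx}$ is nonzero because its inner product with $d1_x$ is $1$.

(c) We may assume $x\notin K$. Write $(1-Q_K)b_{hx}=df$ with $f|_K=0$. Define $f'$ to be zero on the component of $G\setminus K$ containing $x$, and equal to $f$ elsewhere. On each edge, $df'$ equals either $df$ or $0$. Since $f'$ vanishes on $K$,
$$\|df'\|^2=\langle df,df'\rangle=\langle b_{hx},df'\rangle=f'(x)=0.$$
Hence $f(y)=f'(y)=0$, which says that $\langle(1-Q_K)b_{hx},b_{hy}\rangle=0$. ∎

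## 3. Cocycles satisfying a Lyapunov inequality

Let $(\xi_e)_{e\in E}$ be independent standard Gaussians, and write $\xi(v)=\sum_ev(e)\xi_e$ for $v\in\ell^2(E)$. Fix $\ell\ge1$, and let $U$ be uniform on $[0,\ell)$ and independent of $\xi$. Put
$$\phi(x)=U+\xi(b_{1x}).$$

Call an edge $e$ *cut* if $\lfloor\phi(e^-)/\ell\rfloor\ne\lfloor\phi(e^+)/\ell\rfloor$. For every $h$, the variable $\phi(h)\bmod\ell$ is uniform and independent of $\xi$. So the set of cut edges has a $G$-invariant law, and
$$\mathbb P(e\text{ is cut})\le\ell^{-1}\,\mathbb E|\xi(b_{e^-e^+})|\le\ell^{-1}.\tag{3.1}$$
Let $K_h$ be the *cluster* of $h$, that is, its connected component after the cut edges are deleted. Clusters may be infinite.

**Lemma 3.1.** *Put $C_\ell=(6n\ell)^2$. For all $h,x,y\in G$, we have $\mathbb E\|Q_{K_h}b_{hx}\|^2\le C_\ell$ and*
$$\langle b_{hx},b_{hy}\rangle\;\mathbb P(K_h\text{ separates }x\text{ and }y)\le C_\ell.\tag{3.2}$$

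*Proof.* Inequality (3.2) follows from the first assertion, Lemma 2.1(c) and the Cauchy–Schwarz inequality.

For the first assertion, we may take $h=1$ by invariance. Condition on $U$ throughout. Put $\eta_z=\xi(b_{1z})$ and $I=[-U,\ell-U)$, so that $0\in I\subset[-\ell,\ell]$. Then $K_1$ is the component of $1$ in $\{z:\eta_z\in I\}$.

Let $B$ be a finite ball about $1$, and let $K^B$ be the component of $1$ in $\{z\in B:\eta_z\in I\}$. Fix a set $K$ with $\mathbb P(K^B=K)>0$. Let $\partial K$ be the set of vertices in $B\setminus K$ adjacent to $K$, and put $\bar K=K\cup\partial K$. Then
$$\Omega_K:=\{K^B=K\}=\{\eta_z\in I\text{ for }z\in K,\ \ \eta_z\notin I\text{ for }z\in\partial K\}.$$
Write $\|\cdot\|_K$ for the $L^2$-norm conditional on $\Omega_K$, and put $m=\max_{z\in\bar K}\|\eta_z\|_K<\infty$.

*Step 1: $m\le6n\ell$.* For $z\in K$ we have $\|\eta_z\|_K\le\ell$. Let $z\in\partial K$ and $J=\bar K\setminus\{z\}$. By Lemma 2.1(b),
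$$\eta_z=\mu+\zeta,\qquad\mu=\sum_{w\in J}p_J(z,w)\eta_w,$$
where $\zeta$ is a centred Gaussian of variance $\sigma^2\in(0,1]$, independent of $\eta|_J$. Given $\eta|_J$ and $\Omega_K$, the law of $\eta_z$ is therefore $N(\mu,\sigma^2)$ conditioned to avoid $I$.

Consider $N(\mu,\sigma^2)$ conditioned to be at least $a$, where $0\le a\le\ell$, and put $a'=\max(a,\mu)$. This law is stochastically dominated by that of $a'+|\zeta|$. Indeed, raising the threshold to $a'$ increases the law stochastically, and the excess over $a'$ then has a density equal to that of $|\zeta|$ times a nonincreasing function. The conditioned variable is nonnegative, so its $L^2$-norm is at most $|\mu|+\ell+1$. By symmetry, the same bound holds on the other side of $I$.

Since $z$ has a neighbour in $K$, Lemma 2.1(b) now gives
$$\|\eta_z\|_K\le\|\mu\|_K+\ell+1\le\Big(1-\frac1{2n}\Big)m+\frac\ell{2n}+\ell+1\le\Big(1-\frac1{2n}\Big)m+3\ell.$$
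Taking the maximum over $z$ proves $m\le6n\ell$.

*Step 2.* Decompose
$$\eta_x=\xi(Q_{\bar K}b_{1x})+\xi\big((1-Q_{\bar K})b_{1x}\big).$$
The first term is a convex combination of the $\eta_z$ with $z\in\bar K$. The second is centred and independent of $\eta|_{\bar K}$, which determines $\Omega_K$. Hence
$$\mathbb E[\eta_x^2\mid\Omega_K]\le C_\ell+\|(1-Q_{\bar K})b_{1x}\|^2\le C_\ell+\|b_{1x}\|^2-\|Q_Kb_{1x}\|^2.$$
Average over $K$ and use $\mathbb E\eta_x^2=\|b_{1x}\|^2$. This gives $\mathbb E\|Q_{K^B}b_{1x}\|^2\le C_\ell$. As $B$ increases to $G$, the sets $K^B$ increase to $K_1$, and monotone convergence finishes the proof. ∎

**Proposition 3.2.** *Assume (F), and let $\varepsilon>0$. There are a $G$-equivariant operator $0\le A\le P$ and a constant $\Lambda>0$ such that $\operatorname{Tr}A>\delta^{(2)}(G)-\varepsilon$ and the vectors $c_{xy}=Ab_{xy}$ satisfy*
$$\sum_{e\in E}c_{xy}(e)^2\big[R(x,e^-)+R(e^-,y)-R(x,y)\big]\le\Lambda R(x,y)\qquad(x,y\in G).\tag{3.3}$$

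*Proof.* Take $L\ge2$ as in (F). Let $D$ be the random set of edges that lie on some closed path of length at most $L$ containing a cut edge. By (3.1), $\mathbb P(e\in D)\le C/\ell$, where $C$ depends only on $n$ and $L$.

Let $\Pi=P\wedge(1-1_D)$ be the projection onto $\{\omega\in Z:\omega|_D=0\}$, and put
$$A=\mathbb E\,\Pi.$$
The projection $\Pi$ is a measurable, equivariant function of the set of cut edges. So $A$ is equivariant and $0\le A\le P$.

After complexification, the bounded equivariant random operators form a finite von Neumann algebra with trace $\mathbb E\operatorname{Tr}$, namely a matrix algebra over a group measure space algebra. By Kaplansky's formula, $P-\Pi$ is equivalent in this algebra to a subprojection of $1_D$. Thus
$$\operatorname{Tr}A\ge\operatorname{Tr}P-nC/\ell.$$
By (2.1), the trace bound holds once $\ell$ is large. Fix such an $\ell$.

For a cluster $K$, let $\chi_K$ be multiplication by $e\mapsto1_K(e^-)$. We claim that $\chi_K$ commutes with $\Pi$. Let $\omega$ be in the range of $\Pi$, and consider a closed path of length at most $L$.

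- If the path contains a cut edge, then $\omega$ vanishes on all its edges.
- Otherwise the path lies in a single cluster, so $\chi_K\omega$ agrees along the whole path with either $\omega$ or $0$.

In both cases $\chi_K\omega$ sums to zero around the path. By (F), $\chi_K\omega\in Z$, and it clearly vanishes on $D$. So the self-adjoint operator $\chi_K$ preserves the range of $\Pi$, which proves the claim.

If some path $\gamma$ from $x$ to $y$ avoids $K$, then $\chi_K\Pi b_{xy}=\chi_K\Pi\gamma=\Pi\chi_K\gamma=0$. Hence $(\Pi b_{xy})(e)=0$ unless $K_{e^-}$ separates $x$ and $y$. By Cauchy–Schwarz,
$$c_{xy}(e)^2\le\mathbb P(K_{e^-}\text{ separates }x\text{ and }y)\;\mathbb E\big[(\Pi b_{xy})(e)^2\big].$$
Multiply by the nonnegative quantity (2.2) with $h=e^-$, apply (3.2), and sum over $e$. The left side of (3.3) is then at most $2C_\ell\,\mathbb E\|\Pi b_{xy}\|^2\le2C_\ell R(x,y)$. ∎

## 4. Integrating the cocycles

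Fix $A$ and $\Lambda$ as in Proposition 3.2. We have $c_{xy}+c_{yz}=c_{xz}$ and $c_{gx,gy}=g\,c_{xy}$. Put
$$q_{xy}(h)=\sum_jc_{xy}(h,j)^2,\qquad\psi(x,y)=\sum_hq_{xy}(h)=\|c_{xy}\|^2\le R(x,y).$$

### 4.1. A uniqueness lemma

Consider the branching process in which $(x,y)$ splits into $(x,h)$ and $(h,y)$ at rate $q_{xy}(h)$. The next lemma says that it does not explode.

**Lemma 4.1.** *Let $\Phi_t(x,y)$ be complex numbers of modulus at most $1$, continuous in $t\in[0,1]$, such that*
$$\Phi_t(x,y)=1+\int_0^t\sum_hq_{xy}(h)\big[\Phi_s(x,h)\Phi_s(h,y)-\Phi_s(x,y)\big]\,ds.\tag{4.1}$$
*Then $\Phi\equiv1$.*

*Proof.* For nonnegative $f$, define
$$(\mathcal Tf)_t(x,y)=\int_0^t\mathrm e^{-(t-s)\psi(x,y)}\sum_hq_{xy}(h)\big[f_s(x,h)+f_s(h,y)\big]\,ds.$$
Put $v=|1-\Phi|$ and $p_t=1-\mathrm e^{-t\psi}$. By (4.1),
$$1-\Phi_t(x,y)=\int_0^t\mathrm e^{-(t-s)\psi(x,y)}\sum_hq_{xy}(h)\big[1-\Phi_s(x,h)\Phi_s(h,y)\big]\,ds.$$
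Hence $v\le2p$ and $v\le\mathcal Tv$. So $v\le2\mathcal T^kp$ for every $k$.

Let $V_t=\Lambda^{-1}(\mathrm e^{\Lambda t}-1)R$. By (3.3), at each pair $(x,y)$,
$$\partial_tV_t+\psi V_t=R+(\Lambda+\psi)V_t\ge\psi+\sum_hq_{xy}(h)\big[V_t(x,h)+V_t(h,y)\big].$$
Integrating gives $V\ge p+\mathcal TV$. Therefore $\sum_k\mathcal T^kp\le V<\infty$. So $\mathcal T^kp\to0$ pointwise, and $v=0$. ∎

### 4.2. The embeddings

Let $M=L(G)$, with canonical unitaries $u_g$. Let $N$ be generated by $n$ freely independent free Brownian motions $S_j(t)$, $0\le t\le1$, and put $\tilde M=M*N$. For $e=(h,j)$, put $S_e(t)=u_hS_j(t)u_h^*$.

The $S_e$ are freely independent free Brownian motions. They generate a von Neumann algebra $\mathcal B$, and $\tilde M=\mathcal B\rtimes_\sigma G$ with $\sigma_g(S_e)=S_{ge}$. Let $\mathcal B_s$ be generated by the $S_e(r)$ with $r\le s$, and let $\mathsf E_s$ be the conditional expectation onto it.

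**Proposition 4.2.** *For each dyadic $t\in(0,1]$ there is a normal trace-preserving embedding $\alpha_t:M\to\tilde M$ with $\alpha_t(u_g)u_g^*\in\mathcal B$, such that for each $g\in G$,*
$$\Big\|\alpha_t(u_g)u_g^*-1-i\sum_ec_{1g}(e)S_e(t)\Big\|_2=o(\sqrt t)\qquad(t\to0).\tag{4.2}$$

*Proof.* We use two standard consequences of freeness. Let $s<t$ and $X_e=S_e(t)-S_e(s)$.

First, if $a_e\in\mathcal B_s$ are unitaries, then $(a_eX_ea_e^*)_e$ is again a free semicircular family of variance $t-s$, free from $\mathcal B_s$. To check this, expand an alternating centred word. A factor $a_e^*ba_f$ between two consecutive functions of the increments is centred if $e=f$. If $e\neq f$, it splits into a centred part and a scalar. Every resulting word has trace zero.

Second, for $a,b,a',b'\in\mathcal B_s$,
$$\tau\big((a'X_fb')^*\,aX_eb\big)=(t-s)\,1_{e=f}\,\tau(a'^*a)\,\tau(b'^*b).\tag{4.3}$$

*Step 1: a discrete scheme.* Fix a base point $o\in G$ and a mesh $\epsilon\in\{2^{-1},2^{-2},\dots\}$. For grid times $s\in\epsilon\mathbb Z\cap[0,1]$, define unitaries $w_x(s)\in\mathcal B_s$ by $w_x(0)=1$ and
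$$w_x(s+\epsilon)=\exp\big(iH_s(c_{ox})\big)\,w_x(s),$$
where
$$H_s(v)=\sum_ev(e)\,w_{e^-}(s)\big(S_e(s+\epsilon)-S_e(s)\big)w_{e^-}(s)^*.$$
By the first fact, the sum converges in norm for real $v\in\ell^2(E)$, and
$$\|H_s(v)\|=2\sqrt\epsilon\,\|v\|,\qquad\mathsf E_sH_s(v)=0,\qquad\mathsf E_s\big(H_s(v)H_s(v')\big)=\epsilon\langle v,v'\rangle.$$
Put $W_{xy}=w_x^*w_y$, so that $W_{xy}W_{yz}=W_{xz}$. Writing the base point as a superscript, induction on $s$ gives
$$\sigma_g(W^o_{xy})=W^{go}_{gx,gy}.\tag{4.4}$$
We will show that the scheme converges to a limit that does not depend on $o$.

*Step 2: increments.* For grid times $s<t$, put $\Delta=t-s$ and
$$D_{xy}(s,t)=\sum_ec_{xy}(e)\,W_{xe^-}(s)\big(S_e(t)-S_e(s)\big)W_{e^-y}(s).$$
We claim that, as $\Delta\to0$,
$$\big\|\mathsf E_sW_{xy}(t)-\big(1-\tfrac12\Delta\,\psi(x,y)\big)W_{xy}(s)\big\|=O(\Delta^{3/2}),\tag{4.5}$$
$$\|W_{xy}(t)-W_{xy}(s)-iD_{xy}(s,t)\|_2=o(\Delta^{1/2}).\tag{4.6}$$
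The error terms may depend on $x$, $y$ and the base point, but they are uniform in $s$ and in the mesh.

For one step from time $r$, put $H=H_r(c_{ox})$ and $H'=H_r(c_{oy})$. Taylor expansion gives, in operator norm,
$$W_{xy}(r+\epsilon)=W_{xy}(r)+iD_{xy}(r,r+\epsilon)+w_x(r)^*\big(HH'-\tfrac12H^2-\tfrac12H'^2\big)w_y(r)+O(\epsilon^{3/2}).$$
The quadratic term is $O(\epsilon)$, and its image under $\mathsf E_r$ is $-\frac12\epsilon\,\psi(x,y)W_{xy}(r)$. Summing over grid times $s\le r<t$ gives
$$W_{xy}(t)-W_{xy}(s)=i\sum_rD_{xy}(r,r+\epsilon)+O(\Delta),$$
$$\mathsf E_sW_{xy}(t)-W_{xy}(s)=-\tfrac12\psi(x,y)\sum_r\epsilon\,\mathsf E_sW_{xy}(r)+O(\Delta^{3/2}).$$
The second identity shows that $\mathsf E_sW_{xy}(r)-W_{xy}(s)=O(\Delta)$ for $s\le r\le t$. Substituting this back into it proves (4.5).

By unitarity, we also get $\|W_{xy}(r)-W_{xy}(s)\|_2^2\le2\|\mathsf E_sW_{xy}(r)-W_{xy}(s)\|=O(\Delta)$. Terms from different time steps are orthogonal, so (4.3) gives
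$$\begin{aligned}\Big\|\sum_rD_{xy}(r,r+\epsilon)-D_{xy}(s,t)\Big\|_2^2&\le\sum_r\epsilon\sum_hq_{xy}(h)\big(\|W_{xh}(r)-W_{xh}(s)\|_2+\|W_{hy}(r)-W_{hy}(s)\|_2\big)^2\\&\le\Delta\sum_hq_{xy}(h)\min(16,C_h\Delta),\end{aligned}$$
with constants $C_h$ independent of $s$ and of the mesh. By dominated convergence this is $o(\Delta)$, which proves (4.6).

*Step 3: comparison of two schemes.* Let $W,W'$ be the schemes with fixed base points $o,o'$ and meshes $\epsilon,\epsilon'$. Put $\Delta=\max(\epsilon,\epsilon')$. At multiples of $\Delta$, define
$$\Phi_s(x,y)=\tau\big(W'_{xy}(s)^*W_{xy}(s)\big),$$
and interpolate linearly in between.

Expand $\Phi_{s+\Delta}(x,y)$ in the increments of $W_{xy}$ and $W'_{xy}$. Use (4.5) for the two terms containing one increment, and (4.6) and (4.3) for the term containing both. The result is
$$\Phi_{s+\Delta}(x,y)-\Phi_s(x,y)=\Delta\Big[\sum_hq_{xy}(h)\Phi_s(x,h)\Phi_s(h,y)-\psi(x,y)\Phi_s(x,y)\Big]+o(\Delta),\tag{4.7}$$
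uniformly in $s$.

For each pair $(x,y)$, these functions of $s$ are bounded by $1$ and uniformly Lipschitz. By the Arzelà–Ascoli theorem and a diagonal argument, every sequence with $\epsilon,\epsilon'\to0$ has a subsequence along which they converge uniformly in $s$, for every pair. By dominated convergence the limit satisfies (4.1), so it equals $1$ by Lemma 4.1. Hence, for dyadic $t$,
$$\|W_{xy}(t)-W'_{xy}(t)\|_2^2=2-2\operatorname{Re}\Phi_t(x,y)\to0\qquad(\epsilon,\epsilon'\to0).$$

*Step 4: conclusion.* By Step 3, the schemes converge in $\|\cdot\|_2$ to unitaries of $\mathcal B$ that do not depend on the base point. From now on, $W_{xy}(t)$ denotes this limit. It satisfies $W_{xy}W_{yz}=W_{xz}$, and (4.4) gives $\sigma_g(W_{xy})=W_{gx,gy}$.

Therefore $g\mapsto W_{1g}(t)u_g$ is a group homomorphism. Its trace vanishes for $g\ne1$, because $W_{1g}(t)\in\mathcal B$. So it extends to a normal trace-preserving embedding $\alpha_t$ of $M$. Finally, (4.6) with $s=0$ is uniform in the mesh, and its limit is (4.2). ∎

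## 5. Proof of Theorem A and Corollary B

### 5.1. Unitary microstates

Write $\operatorname{tr}$ for the normalized matrix trace. For tuples, put $\|x\|_2^2=\sum_l\operatorname{tr}(x_l^*x_l)$, and use the same notation with $\tau$ in $\tilde M$. Let $\operatorname{Sep}_\epsilon$ denote the largest cardinality of an $\epsilon$-separated subset. Jung's packing formula [J1] is
$$\delta_0(X)=\limsup_{\epsilon\to0}\frac1{|\log\epsilon|}\,\sup_{r}\,\inf_{m,\gamma}\,\limsup_{k\to\infty}\frac1{k^2}\log\operatorname{Sep}_\epsilon\Gamma_r(X;m,k,\gamma).$$
Here $\Gamma_r(X;m,k,\gamma)$ consists of the tuples of self-adjoint $k\times k$ matrices of norm at most $r$ whose moments of degree at most $m$ are within $\gamma$ of those of $X$.

Let $u=(u_1,\dots,u_n)$, where $u_l=u_{g_l}$. A *test* $\mathcal O$ is a finite set of words in the free group on $n$ letters, together with a number $\gamma>0$. Put
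$$\Gamma(\mathcal O,k)=\{x\in U(k)^n:|\operatorname{tr}w(x)-\tau(w(u))|<\gamma\text{ for all words }w\text{ of }\mathcal O\},$$
$$\mathcal P(\epsilon)=\inf_{\mathcal O}\limsup_k k^{-2}\log\operatorname{Sep}_\epsilon\Gamma(\mathcal O,k).$$
Hyperlinearity gives $\mathcal P\ge0$. We also have
$$\delta_0(X)\ge\limsup_{\epsilon\to0}\mathcal P(\epsilon)/|\log\epsilon|.\tag{5.1}$$

To see this, write $X=f(u)$ and $u=f'(X)$, where $f$ is a tuple of self-adjoint elements of the free group algebra and $f'$ is a tuple of polynomials. The entries of $f(x)$ have norm at most some fixed $r$. On tuples with this norm bound, $f'$ is $C$-Lipschitz for $\|\cdot\|_2$, with $C$ independent of $k$. Given $m,\gamma,\epsilon$, a fine enough test ensures that $f(x)\in\Gamma_r(X;m,k,\gamma)$ and $\|f'(f(x))-x\|_2<\epsilon/4$. So $f$ sends $\epsilon$-separated sets to $\epsilon/(2C)$-separated sets, which proves (5.1).

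By (1.1), (5.1) and Proposition 3.2, Theorem A follows once we prove
$$\limsup_{\epsilon\to0}\mathcal P(\epsilon)/|\log\epsilon|\ge\nu\qquad\text{whenever }0<\nu<\operatorname{Tr}A.\tag{5.2}$$

### 5.2. A small-ball estimate

Since $0\le A\le1$, there is $\lambda>0$ with $\operatorname{Tr}1_{[2\lambda,1]}(A)>\nu$. Put $C_0=\sqrt n+1$ and $C_1=3\sqrt{\mathrm e/\nu}/\lambda$. Let $\theta<\min(1,C_1^{-1})$ be a power of $2$, small enough that
$$\operatorname{Tr}1_{[2\lambda,1]}(A)-\theta^2/\lambda^2>\nu.$$

Choose a real equivariant operator $T$ such that the vectors $T_l=T1_{(1,l)}$ are finitely supported and
$$\operatorname{Tr}|T-A|^2=\sum_l\|T_l-c_{1g_l}\|^2<\theta^2.$$
On the range of $1_{[2\lambda,1]}(A)\wedge1_{[0,\lambda]}(|T|)$ we have $\|(A-T)v\|\ge\lambda\|v\|$. So this projection has trace at most $\theta^2/\lambda^2$, and therefore
$$\operatorname{Tr}1_{(\lambda,\infty)}(|T|)>\nu.\tag{5.3}$$

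Choose a word $\hat h$ representing each $h\in G$. For an $n$-tuple $x$ of unitaries, define a real linear map on self-adjoint $n$-tuples by
$$(T^xs)_l=\sum_{h,j}T_l(h,j)\,\hat h(x)\,s_j\,\hat h(x)^*.$$

Consider a sequence of tuples $x\in U(k)^n$, with $k\to\infty$, converging in $*$-distribution to $u$. On self-adjoint matrices, conjugation by $w(x)$ has trace $k^2|\operatorname{tr}w(x)|^2$, and $|\operatorname{tr}w(x)|^2\to\tau(w(u))\in\{0,1\}$. So the moments of $(T^x)^*T^x$, normalized by $k^{-2}$, converge to the $\operatorname{Tr}$-moments of $T^*T$. By (5.3), $T^x$ eventually has at least $d_k=\lceil\nu k^2\rceil$ singular values greater than $\lambda$.

Let $s$ be an $n$-tuple of independent GUE matrices with $\mathbb E\operatorname{tr}s_j^2=1$. Its coordinates in a $\|\cdot\|_2$-orthonormal basis have variance $k^{-2}$. A suitable $d_k$-dimensional orthogonal projection of $T^xs$ therefore has density at most $\big(k/(\lambda\sqrt{2\pi})\big)^{d_k}$. A ball of radius $3\theta$ in that dimension has volume at most $(3\theta)^{d_k}(2\pi\mathrm e/d_k)^{d_k/2}$. Hence, eventually along the sequence,
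$$\sup_z\mathbb P\big(\|T^xs-z\|_2\le3\theta\big)\le(C_1\theta)^{\nu k^2},\tag{5.4}$$
where $z$ ranges over all $n$-tuples of matrices.

### 5.3. Many microstates near each microstate

**Lemma 5.1.** *Let $\rho$ be a sufficiently small power of $2$, depending on $\theta$. For every test $\mathcal O$ there are a test $\mathcal O'$ and an integer $k_0$ with the following property. If $k\ge k_0$ and $x\in\Gamma(\mathcal O',k)$, then*
$$\operatorname{Sep}_{\theta\rho}\{y\in\Gamma(\mathcal O,k):\|y-x\|_2<C_0\rho\}\ge\tfrac12(C_1\theta)^{-\nu k^2}.\tag{5.5}$$

*Proof.* Put $\bar S_j=S_j(\rho^2)/\rho$ and $Y_l=\alpha_{\rho^2}(u_l)$. The tuple $Y$ has the same $*$-distribution as $u$. By (4.2), for small $\rho$,
$$\|Y-u\|_2<C_0\rho,\qquad\big\|\big(Y_lu_l^*-1-i\rho(T^u\bar S)_l\big)_l\big\|_2<2\theta\rho.\tag{5.6}$$

Now fix $\mathcal O$. The algebra $N$ is generated by a countable free family of standard semicircular elements containing $\bar S$. Approximate a self-adjoint logarithm of each $Y_l$ in $\|\cdot\|_2$ by a self-adjoint $*$-polynomial $p_l(u,\bar S,S')$, where $S'$ consists of finitely many other members of this family. Since $\|\mathrm e^{ia}-\mathrm e^{ib}\|_2\le\|a-b\|_2$, we can arrange that the unitaries $\exp(ip_l(u,\bar S,S'))$ still satisfy (5.6) and the inequalities of $\mathcal O$.

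Suppose that no $\mathcal O'$ and $k_0$ work. Then there is a sequence of tuples $x\in U(k)^n$, with $k\to\infty$, that converges in $*$-distribution to $u$ and violates (5.5). Let $s,s'$ be independent tuples of independent GUE matrices, and put $y_l=\exp(ip_l(x,s,s'))$.

By Voiculescu's asymptotic freeness theorem ([V1]; see [AGZ, §5.4]), $(x,s,s')$ converges in $*$-distribution to $(u,\bar S,S')$, in probability. The GUE matrices have norm at most $3$ with probability tending to one, so the convergence extends to expressions involving $y$. Thus eventually, with probability at least $\frac12$,
$$y\in\Gamma(\mathcal O,k),\qquad\|y-x\|_2<C_0\rho,\qquad\big\|\big(y_lx_l^*-1-i\rho(T^xs)_l\big)_l\big\|_2<2\theta\rho.$$

Let $\Sigma$ be a maximal $\theta\rho$-separated subset of the set in (5.5). On the event above, $y$ is within $\theta\rho$ of some $y'\in\Sigma$. Then $T^xs$ is within $3\theta$ of the tuple $\big((y'_lx_l^*-1)/(i\rho)\big)_l$. By (5.4),
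$$\tfrac12\le|\Sigma|\,(C_1\theta)^{\nu k^2}.$$
This contradicts the choice of $x$. ∎

*Proof of Theorem A.* Fix a power of two $C_2\ge2C_0+1$. Apply Lemma 5.1 at each point of a $C_2\rho$-separated subset of $\Gamma(\mathcal O',k)$. Points obtained from different centres are at distance at least $\rho$, so the union of the resulting sets is $\theta\rho$-separated. Since $\mathcal O$ was arbitrary,
$$\mathcal P(\theta\rho)\ge\mathcal P(C_2\rho)+\nu\log\frac1{C_1\theta}$$
for all sufficiently small powers of two $\rho$.

Iterate this along $\epsilon_j=\epsilon_0(\theta/C_2)^j$, where $\epsilon_0$ is a small power of two, and use $\mathcal P(\epsilon_0)\ge0$. We obtain
$$\limsup_{\epsilon\to0}\frac{\mathcal P(\epsilon)}{|\log\epsilon|}\ge\nu\,\frac{\log(1/(C_1\theta))}{\log(C_2/\theta)}.$$
The constants $C_1$ and $C_2$ do not depend on $\theta$. Letting $\theta\to0$ proves (5.2), and hence the theorem. ∎

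*Proof of Corollary B.* Sofic groups are hyperlinear, and $\beta_0(G)=0$ because $G$ is infinite. If $\beta_1(G)>0$, Theorem A gives generators of $L(G)$ with $\delta_0>1$. By [J3], every finite generating tuple of a strongly 1-bounded algebra has $\delta_0\le1$, so $L(G)$ is not strongly 1-bounded. If $\beta_1(G)=0$, then $L(G)$ is strongly 1-bounded by [S2]. The last assertion follows because strong 1-boundedness depends only on the tracial von Neumann algebra. ∎

## 6. Proof of Theorem C

We follow the approach of Dabrowski and Ioana [DI], who transfer structure theorems for free products through an embedding. Since $\delta^{(2)}(G)>1$, we can choose $A$ in Proposition 3.2 with $\operatorname{Tr}A>1$. Put $\alpha=\alpha_1$ and $W_g=W_{1g}(1)$.

**Lemma 6.1.** *There is a sequence $h_i\in G$ such that, for all $x,y\in\tilde M$,*
$$\|\mathsf E_M(x\,\alpha(u_{h_i})\,y)\|_2\to0\qquad\text{and}\qquad\|\mathsf E_N(x\,\alpha(u_{h_i})\,y)\|_2\to0.$$

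*Proof.* We first show that $\psi$ is unbounded. Otherwise the cocycle $g\mapsto c_{1g}$ is bounded, so $c_{xy}=y\zeta-x\zeta$ for some $\zeta\in\ell^2(E)$. As $A$ is self-adjoint, this gives $A1_e=df_e$, where $f_e(h)=\zeta(h^{-1}e)$ belongs to $\ell^2(G)$. The range of $A$ then lies in $\overline{d\,\ell^2(G)}$, which has dimension at most $1$. This contradicts $\operatorname{Tr}A>1$. So we can choose $h_i$ with $\psi(1,h_i)\to\infty$.

Identify $L^2(\mathcal B)$ with the full Fock space, and let $W_g^{(m)}$ be the component of $W_g$ of degree $m$. We claim that
$$\|W_{h_i}^{(m)}\|_2\to0\quad\text{for each }m.\tag{6.1}$$

Take a free copy $\tilde S$ of the family $S=(S_e)$. Let $W'$ be constructed like $W$, but from $S'=\frac12S+\frac{\sqrt3}2\tilde S$. By second quantization,
$$\Phi_t(x,y):=\tau\big(W'_{xy}(t)^*W_{xy}(t)\big)=\sum_m2^{-m}\|W_{xy}(t)^{(m)}\|_2^2.$$
Estimates (4.5) and (4.6) hold for both schemes relative to the joint filtration of $S$ and $\tilde S$, since they use only that increments are free from the past. In (4.3), pairing an increment of $S'$ with one of $S$ gives an extra factor $\frac12$. So (4.7) holds with a factor $\frac12$ in front of the sum. Passing to the limit, $\Phi$ extends continuously to $t\in[0,1]$ and satisfies
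$$\Phi_t(x,y)=\mathrm e^{-t\psi(x,y)}+\tfrac12\int_0^t\mathrm e^{-(t-s)\psi(x,y)}\sum_hq_{xy}(h)\Phi_s(x,h)\Phi_s(h,y)\,ds.$$

For $0<r\le1$, put
$$a(r)=\limsup_{\psi(x,y)\to\infty}\ \sup_{r\le t\le1}\Phi_t(x,y)\in[0,1].$$
For $t\ge r$, the part of the integral over $[0,r/2]$ is at most $\mathrm e^{-r\psi(x,y)/2}$. For every $h$, at least one of $\psi(x,h)$ and $\psi(h,y)$ is at least $\psi(x,y)/4$. Hence $a(r)\le\frac12a(r/2)$. Iterating gives $a(1)=0$, which proves (6.1).

By density, it suffices to prove the lemma for $x=u_gp$ and $y=p'u_{g'}$, where $p,p'$ are polynomials in the $S_e(t)$. Then
$$\|\mathsf E_M(x\,\alpha(u_{h_i})\,y)\|_2=|\tau(W_{h_i}\,\sigma_{h_i}(p')\,p)|.$$
The elements $\sigma_{h_i}(p')p$ have bounded norm and bounded degree, so this tends to zero by (6.1). Finally, $x\,\alpha(u_{h_i})\,y\in\mathcal Bu_{gh_ig'}$, which is orthogonal to $N\subset\mathcal B$ for all large $i$. ∎

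We use Popa's intertwining relation $\prec$. By [P2], $Q\not\prec D$ holds exactly when some net of unitaries $q_i\in Q$ satisfies $\|\mathsf E_D(xq_iy)\|_2\to0$ for all $x,y$ in the ambient algebra.

We also use the following case of Vaes's theorem [Va, Theorem A], which extends [Io]. Let $Q$ be an amenable von Neumann subalgebra of a tracial amalgamated free product $M_1*_BM_2$, and let $\mathcal N$ be the von Neumann algebra generated by its normalizer. Then at least one of the following holds:

1. $Q\prec B$;
2. $\mathcal N\prec M_1$ or $\mathcal N\prec M_2$;
3. $\mathcal N$ is amenable relative to $B$.

*Proof of Theorem C.* Let $D$ be $\mathbb C$ or $L^\infty(Y)$, and let $\mathcal M=D\rtimes G$, with canonical unitaries $v_g$. Suppose that $Q\subset\mathcal M$ is a Cartan subalgebra. Define a trace-preserving embedding
$$\Theta:\mathcal M\to\mathcal M\bar\otimes\tilde M=(\mathcal M\bar\otimes M)*_{\mathcal M\otimes1}(\mathcal M\bar\otimes N),\qquad\Theta(av_g)=av_g\otimes\alpha(u_g)\quad(a\in D).$$
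Apply Vaes's theorem to $\Theta(Q)$. The corresponding algebra $\mathcal N$ contains $\Theta(\mathcal M)$.

By Lemma 6.1, the unitaries $\Theta(v_{h_i})$ exclude alternative 2.

Alternative 3 gives an $\mathcal N$-central state on $\mathcal M\bar\otimes B(L^2\tilde M)$. Its restriction to $1\otimes B(L^2\tilde M)$ is invariant under conjugation by each $\alpha(u_g)$. These unitaries permute the summands of $L^2\tilde M=\bigoplus_hL^2(\mathcal B)u_h$ by left translation. So the state restricts to an invariant mean on $\ell^\infty(G)$. This is impossible, because amenable groups have $\beta_1=0$.

Hence $\Theta(Q)\prec\mathcal M\otimes1$. We deduce that $Q\prec D$. Otherwise there are unitaries $q_i=\sum_gq_{i,g}v_g$ in $Q$ with $\|q_{i,g}\|_2\to0$ for every $g$. For $x,y\in\tilde M$,
$$\big\|\mathsf E_{\mathcal M\otimes1}\big((1\otimes x)\Theta(q_i)(1\otimes y)\big)\big\|_2^2=\sum_g\|q_{i,g}\|_2^2\,|\tau(\alpha(u_g)yx)|^2.$$
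This tends to zero, since $\|q_{i,g}\|_2\le1$ and $\sum_g|\tau(\alpha(u_g)yx)|^2<\infty$ by Bessel's inequality. That contradicts $\Theta(Q)\prec\mathcal M\otimes1$.

If $D=\mathbb C$, then $Q\prec D$ is impossible, because a maximal abelian subalgebra of the diffuse algebra $L(G)$ is diffuse. If $D=L^\infty(Y)$, then $Q$ and $D$ are Cartan subalgebras of a II$_1$ factor with $Q\prec D$, so they are unitarily conjugate by [P1, Theorem A.1]. ∎
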